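# On the Complexity of Probabilistic Queries with Negation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the complexity of computing the probability of an existential sentence on a tuple-independent probabilistic database. Dalvi and Suciu proved that, for existential positive sentences, this problem is either polynomial-time solvable or #P-hard. With negation, such a dichotomy has been known only for restricted fragments. We prove it for all equality-free existential sentences, all equality-free universal sentences, and all Boolean combinations of these. No restriction is placed on the arity, the number of variables, or the repetition of relation symbols. The proof studies the partial structures that cannot be completed to a model. We show that, unless the problem is #P-hard, these are described by finitely many hierarchical obstructions, and that the computation then reduces to signatures of lower arity.

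## 1 Introduction

**Background.** In a tuple-independent probabilistic database, each atom over a finite domain is true independently with a given probability. *Probabilistic query evaluation* asks for the probability that a fixed sentence holds. In statistical relational learning, the same task is known as asymmetric weighted first-order model counting.

The central result on this problem is due to Dalvi and Suciu [3]: for each existential positive sentence, it is either polynomial-time solvable or #P-hard. Kenig and Suciu [6] showed that the probabilities $0,\frac12,1$ suffice for hardness. Amarilli and Ceylan [1] extended the dichotomy to all homomorphism-closed queries on signatures of arity two.

Much less is known when a symbol may occur both positively and negatively, as it does in rules such as transitivity. Gribkoff, Van den Broeck, and Suciu [5] proved a dichotomy for a fragment of two-variable clausal sentences. Fink and Olteanu [4] proved one for a fragment of relational algebra without repeated symbols. To our knowledge, the question for general existential or universal sentences has remained open; see [5] and the survey [8].

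One obstacle is the following. In the positive case, a reduction can switch off every atom that it does not need. With negation, there may be no harmless value for such an atom. A sparse input graph then brings with it a dense background of further atoms, whose contribution must be controlled.

**Overview of results.** We prove the dichotomy for every Boolean combination of equality-free existential sentences (Theorem 4 and Corollary 5). It rests on two structural theorems about queries that are not #P-hard.

- The partial structures that cannot be completed are exactly those admitting a homomorphism from one of finitely many hierarchical obstructions (Theorem 6).
- The query has a maximal component whose set of models is a Cartesian product. In each non-constant factor, all atoms share an element (Theorem 7).

Such a component can be evaluated by induction on the arity. It can then be subtracted from the query, and the argument repeated.

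One step of our proof follows Chen [2], who classified existential positive model checking. He retains only the extremal disjuncts of a union, and isolates one of them using inputs that project onto its canonical structure. In Lemma 9, we likewise retain only the extremal disjuncts of the union that describes non-completability. Extremality forces the obstructions to be hierarchical. Our hard inputs replicate a fixed template, and resemble his in that they project onto it. We make these inputs symmetric, which allows the background to be divided out.

Several other ideas have precedents. Our cuts, and their minimization by weight, adapt the dissociation of tight edges of Amarilli and Ceylan [1]. The link between vanishing determinants and factorization is used in [3,6]. Subtracting components plays the role of Möbius inversion in [3], and the states of Section 6 are a finite version of maximal existential types. The only hardness result that we import is Theorem 3.

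## 2 Preliminaries

**Structures.** Signatures are finite and relational, and nullary symbols are allowed. We write $r$ for the maximum arity. An *atom* over a set $D$ has the form $R(d_1,\dots,d_k)$ with $d_i\in D$; the $d_i$ are its *elements*. A *literal* is an atom or a negated atom. An atom or literal *contains* a set $S$ if every member of $S$ is among its elements.

A *partial structure* is a finite set of literals. A *structure* on a finite non-empty domain $D$ has exactly one of the two literals for each atom over $D$; we also view it as a truth assignment. A *homomorphism* $P\to P'$ is a map on elements that sends literals of $P$ to literals of $P'$. Any map from a set $D$ to the domain of a structure is a homomorphism from a unique structure on $D$, called the *pullback*.

A partial structure is a *core* if all its endomorphisms are automorphisms. Every partial structure is homomorphically equivalent to a core. A partial structure is *hierarchical* if, for any two elements, the sets of literals in which they appear are disjoint or nested.

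**Formulas.** All sentences are equality-free. The non-models of a universal sentence are the structures that admit a homomorphism from one of finitely many partial structures. Conversely, every such condition is expressed by a universal sentence.

A *query* is a function on structures of the form
$$\Phi=\sum_i c_i\mathbf 1_{\phi_i},$$
where the sum is finite, the $c_i$ are rational, and $\mathbf 1_{\phi_i}$ is the indicator of a universal sentence $\phi_i$. Queries include the constants and are closed under products. Hence the indicator of any Boolean combination of existential sentences is a query.

Relative to $\Phi$, a partial structure is *consistent* if it has a homomorphism to a structure $\mathbf B$ with $\Phi(\mathbf B)\ne0$. If $P\to P'$ and $P'$ is consistent, then so is $P$. By pullback, a consistent partial structure extends to a consistent structure on any domain that includes its elements.

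An *anchor* is a structure $\mathbf N$ with $\Phi(\mathbf N)\neq0$ such that $\Phi(\mathbf B)=\Phi(\mathbf N)$ for every consistent structure $\mathbf B$ with $\mathbf N\to\mathbf B$.

**Proposition 1.** *Every consistent partial structure $P$ has a homomorphism to an anchor.*

*Proof.* Among the structures $\mathbf N$ with $P\to\mathbf N$ and $\Phi(\mathbf N)\ne0$, take one that violates a maximal set of the $\phi_i$. Violations persist along homomorphisms. So if $\mathbf N\to\mathbf B\to\mathbf B'$ and $\Phi(\mathbf B')\ne0$, all three structures violate the same sentences. □

**Products.** Let $\mathcal M$ be a non-empty set of assignments to a finite set of atoms. A set $E$ of atoms is a *factor* if $\mathcal M$ is the Cartesian product of its projections to $E$ and to the complement of $E$. The factors form a Boolean algebra. Its minimal non-empty members are the *blocks* of $\mathcal M$.

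The *generating polynomial* of $\mathcal M$ has a variable for each atom, and a monomial for each assignment, namely the product of its true atoms. A *weighting* of $\mathcal M$ is a polynomial with the same monomials and positive coefficients.

A finite family $(\mathcal M_{st})$ of such sets, over the same atoms, *splits* if the atoms can be partitioned into two parts so that $\mathcal M_{st}=\mathcal A_s\times\mathcal B_t$ for all $s,t$.

**Lemma 2.** *If a family splits, its matrix of generating polynomials has rank one. Conversely, if some matrix $(F_{st})$ of weightings has rank one, the family splits.*

*Proof.* The first claim is immediate. For the second, let $a_s$ be the greatest common divisor of row $s$. After division by the $a_s$, the rows agree up to constants, so we may write $F_{st}=a_sb_t$. As each $F_{st}$ is multilinear, no variable occurs both in some $a_s$ and in some $b_t$. The monomials of $F_{st}$ are therefore exactly the products of a monomial of $a_s$ and a monomial of $b_t$. □

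In particular, suppose that each index set carries a connected graph. Then the family splits as soon as every $2\times2$ subfamily on adjacent indices does.

**Computational problems.** The input of $\mathsf{WMC}(\Phi)$ is a domain $D$, with a non-negative rational weight $z(\ell)$ for each literal over $D$. The output is
$$\sum_{\mathbf B\text{ on }D}\Phi(\mathbf B)\prod_{\ell\in\mathbf B}z(\ell).$$
Probabilistic query evaluation is the case in which complementary weights sum to 1. By scaling, the two problems are equivalent. To *pin* a literal is to give its negation weight 0. We call $\Phi$ *hard* if $\mathsf{WMC}(\Phi)$ is #P-hard under polynomial-time Turing reductions.

**Theorem 3.** *(Provan and Ball [7]) Counting the independent sets of a bipartite graph is #P-hard.*

## 3 Complexity Classification

The following is our classification theorem.

**Theorem 4.** *For every query $\Phi$, the problem $\mathsf{WMC}(\Phi)$ is polynomial-time solvable or #P-hard.*

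**Corollary 5.** *For every Boolean combination of equality-free existential sentences, probabilistic query evaluation is polynomial-time solvable or #P-hard.*

We derive Theorem 4 from the next two theorems, whose proofs occupy Sections 4–6. In both, we assume that $r\ge1$ and that $\Phi$ is neither hard nor identically zero.

**Theorem 6.** *There is a finite set of hierarchical partial structures, called obstructions, such that a partial structure is inconsistent if and only if some obstruction maps homomorphically to it. Over a fixed signature, only finitely many classes of inconsistent partial structures arise in this way.*

**Theorem 7.** *There are an anchor $\mathbf N$ and a universal sentence $\kappa$ with the following properties.*

- *A structure $\mathbf B$ satisfies $\kappa$ if and only if the disjoint union $\mathbf B\sqcup\mathbf N$ is consistent.*
- *On every domain, each block of the set of models of $\kappa$ either has an element common to all its atoms, or is a single atom with the same value in all models.*

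*Proof.* (Proof of Theorem 4) We use induction on $r$; the case $r=0$ is trivial. Let $\Phi$ be neither hard nor zero. Take $\mathbf N$ and $\kappa$ from Theorem 7, and put $c=\Phi(\mathbf N)$. If $\mathbf N\to\mathbf B$, then $\mathbf B\sqcup\mathbf N\to\mathbf B$. Hence
$$\Phi(\mathbf B)=c\,\mathbf 1_\kappa(\mathbf B)\quad\text{whenever }\mathbf N\to\mathbf B.\tag{1}$$

We first solve $\mathsf{WMC}(\mathbf 1_\kappa)$ in polynomial time. Small domains are handled by enumeration. By adding an indeterminate to all weights and interpolating, we may assume that the weights are positive.

Let $C\subseteq D$ consist of two disjoint copies of the domain of $\mathbf N$. Map both copies onto $\mathbf N$, and map all other elements to one fixed element. The pullback $\mathbf B_0$ satisfies $\kappa$. Scale the weights so that its literals have weight 1.

For $S\subseteq D$, let $Z_S>0$ be the total weight of the models of $\kappa$ that agree with $\mathbf B_0$ on all atoms not containing $S$. Then $Z_\emptyset$ is the desired value, and $Z_S=1$ for $|S|>r$. Each $Z_S$ is a product with one term per block. A constant atom contributes 1. If all atoms of a block contain $x$, the block contributes equally to $Z_S$ and $Z_{S\cup\{x\}}$. Therefore
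$$\prod_{S\subseteq D}Z_S^{(-1)^{|S|}}=1,$$
and it suffices to compute $Z_S$ for $1\le|S|\le r$.

Fix such an $S$. One of the two copies of $\mathbf N$ misses an element of $S$, so (1) applies to every structure that agrees with $\mathbf B_0$ on the atoms not containing $S$. We encode these structures on the domain $D'=D\setminus(C\cup S)$. Introduce a symbol for each way of filling some positions of an original symbol with elements of $C\cup S$ so that all of $S$ is used. The new symbols have arity less than $r$.

In each $\phi_i$, substitute elements of $C\cup S$ for subsets of the variables in all possible ways, and take the conjunction. Replace the atoms containing $S$ by the new symbols. Replace the other atoms by their truth values in $\mathbf B_0$; these do not depend on the values in $D'$ of the remaining variables.

This gives a query $\Phi_S$ of lower arity such that $\mathsf{WMC}(\Phi_S)$ computes $cZ_S$. By pinning, $\mathsf{WMC}(\Phi_S)$ reduces to $\mathsf{WMC}(\Phi)$. So $\Phi_S$ is not hard, and by induction it is polynomial-time solvable. Up to renaming, only finitely many queries $\Phi_S$ occur. Thus $\mathsf{WMC}(\mathbf 1_\kappa)$ is polynomial-time solvable.

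Now put $\Phi'=\Phi-c\mathbf 1_\kappa$. The problems for $\Phi$ and $\Phi'$ are polynomial-time equivalent. Every partial structure consistent for $\Phi'$ is consistent for $\Phi$, while by (1), $\mathbf N$ is not consistent for $\Phi'$. So repeating the argument makes the class of inconsistent partial structures grow strictly. By Theorem 6, we reach the zero query after finitely many steps. □

## 4 Replication

This section gives the reduction behind both structural theorems.

A *template* is a finite set of elements partitioned into possibly empty parts $C,U,V,W$. An atom or literal over a template is

- *central* if its elements lie in $C$;
- *left* if it is not central and its elements lie in $C\cup U$;
- *right* if it is not central and its elements lie in $C\cup V$;
- *middle* otherwise.

For non-empty finite sets $X,Y$, put
$$D(X,Y)=C\cup(U\times X)\cup(V\times Y)\cup(W\times X\times Y).$$
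Each pair $(x,y)$ determines a copy of the template in $D(X,Y)$, which we indicate by the superscript $xy$. The copy of a left literal depends only on $x$, and that of a right literal only on $y$. The copies of a middle literal are pairwise distinct.

A *gadget* consists of a template together with:

- a partial structure $\Pi$ whose central part includes an anchor;
- a left literal $f$ and a right literal $g$;
- a non-negative integer $\lambda(\ell)$ for each literal $\ell$ over the template;
- a set $\Gamma$ of middle atoms.

The *score* of a structure $\mathbf B$ on $D(X,Y)$ is the sum of $\lambda(\ell)$ over all triples $(\ell,x,y)$ with $\ell^{xy}\in\mathbf B$. Let $a\in\{0,1\}^X$ and $b\in\{0,1\}^Y$. Consider the consistent structures that include every $\Pi^{xy}$ and give each $f^x$ the value $a_x$ and each $g^y$ the value $b_y$. Let $\mathrm{Opt}(a,b)$ be the set of those with maximum score.

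**Lemma 8.** *Suppose that a gadget and a non-splitting family $(\mathcal C_{st})_{s,t\in\{0,1\}}$ of sets of assignments to $\Gamma$ satisfy the following for all $X,Y,a,b$.*

- *The set $\mathrm{Opt}(a,b)$ is non-empty.*
- *Under the uniform distribution on it, the restrictions to the sets $\Gamma^{xy}$ are mutually independent.*
- *The restriction to $\Gamma^{xy}$ has support $\mathcal C_{a_xb_y}$.*

*Then $\Phi$ is hard.*

*Proof.* Given a bipartite graph $(X,Y,E)$, let $e(a,b)$ be the number of edges $xy$ with $a_x=b_y=1$. By Theorem 3, it suffices to count, for each $k$ and $l$, the pairs $(a,b)$ with $|a|=k$, $|b|=l$ and $e(a,b)=0$. This is easy if $k\in\{0,|X|\}$ or $l\in\{0,|Y|\}$, so assume otherwise.

The construction is invariant under permutations of $X$ and of $Y$. Hence the following depend only on $X,Y,k,l$:

- the maximum score;
- the number $\nu=|\mathrm{Opt}(a,b)|$;
- the probability generating polynomial $F_{st}$ of the restriction to $\Gamma^{xy}$, for any pair with $(a_x,b_y)=(s,t)$.

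Pin all copies of $\Pi$. Because of the anchor, the oracle then returns a fixed non-zero multiple of the total weight of the consistent structures. Multiply the weights by powers of three indeterminates that record $|a|$, $|b|$ and the score. All degrees are polynomially bounded. Interpolation therefore extracts the contribution of the sets $\mathrm{Opt}(a,b)$ with $|a|=k$ and $|b|=l$. With additional pins, it also yields $\nu$ and the coefficients of the $F_{st}$.

Now give $f^x$ weight $u_x$ and $g^y$ weight $v_y$. For each edge $xy$, weight the positive literals on $\Gamma^{xy}$ by a positive vector $\zeta$. Leave the other weights at 1. By independence, the extracted value is
$$\nu\sum_{|a|=k,\,|b|=l}\ \prod_xu_x^{a_x}\prod_yv_y^{b_y}\prod_{xy\in E}F_{a_xb_y}(\zeta).$$
Choose $u_x=(F_{00}/F_{10})^{\deg x}$ and $v_y=(F_{00}/F_{01})^{\deg y}$, evaluated at $\zeta$. The value becomes
$$\nu F_{00}^{|E|}\sum_{|a|=k,\,|b|=l}\gamma^{e(a,b)},\qquad\text{where }\gamma=\frac{F_{00}F_{11}}{F_{01}F_{10}}.$$

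By Lemma 2, $\gamma$ is a non-constant function of $\zeta$. Each of its level sets lies in the zero set of a non-zero polynomial of degree at most $2|\Gamma|$. By the Schwartz–Zippel lemma, $\gamma$ thus takes at least $|E|+1$ values on the polynomial-size grid $\{1,\dots,2|\Gamma|(|E|+1)\}^\Gamma$. Interpolating in $\gamma$ gives the constant coefficient, which is the required count. □

## 5 Obstructions

We now prove Theorem 6. A *cut* of a partial structure $P$ is a template that includes its elements. It divides $P$ into sets $K,L,R,M$ of central, left, right and middle literals. The *weight* of the cut is $|M|$.

The *dissociation* of the cut is the union of $K\cup L\cup M$ and $K\cup M\cup R$, renamed so that the two halves share only elements of $C$. The cut is *tight* if $P$ is inconsistent and the dissociation is consistent.

*Example 1.* For the sentence expressing that $E$ is transitive, $P=\{E(c,u),E(u,v),\neg E(c,v)\}$ is inconsistent. Take $C=\{c\}$, $U=\{u\}$ and $V=\{v\}$. The dissociation is $\{E(c,u),E(u,v'),E(u',v),\neg E(c,v)\}$, which is consistent. So this cut is tight. □

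**Lemma 9.** *If no partial structure has a tight cut, the conclusion of Theorem 6 holds.*

*Proof.* Regard positive and negative literals as facts over separate symbols. For a partial structure $J$ and a set $C$, define a primitive positive formula $\theta_{J,C}$, with free variables from $C$, by the first applicable rule.

1. If all elements of $J$ lie in $C$, take the conjunction of $J$.
2. If $J$ has literals $f,g$ whose sets of elements outside $C$ are non-empty and disjoint, take $\theta_{J-f,C}\wedge\theta_{J-g,C}$.
3. Choose a literal whose set $F$ of elements outside $C$ is non-empty, and take $\exists F\,\theta_{J,C\cup F}$.

In rule 3, every literal with an element outside $C$ meets $F$. The quantifier rank is therefore at most $r+(r-1)+\dots+1$. Also, $J$ satisfies $\theta_{J,\emptyset}$.

Let $B$ be a partial structure, and let $\alpha$ map $C$ to elements of $B$. Write $B+_\alpha J$ for the union of $B$ with a copy of $J$ in which $C$ is mapped by $\alpha$ and all other elements are fresh. We claim that if $B\models\theta_{J,C}[\alpha]$ and $B+_\alpha J$ is inconsistent, then $B$ is inconsistent. We follow the recursion.

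Under rule 1, $B+_\alpha J=B$. Under rule 3, extend $\alpha$ by witnesses to $\alpha'$. Then $B+_\alpha J\to B+_{\alpha'}J$, and induction applies.

Under rule 2, cut $B+_\alpha J$ by taking the fresh elements of $f$ as $U$, those of $g$ as $V$, and the other fresh elements as $W$. The cut is not tight, so its dissociation is inconsistent. The dissociation maps to $(B+_\alpha(J-g))+_\alpha(J-f)$. Two applications of the induction hypothesis prove the claim.

Thus a partial structure is inconsistent exactly when it satisfies $\theta_{J,\emptyset}$ for some inconsistent $J$. Up to equivalence, there are finitely many sentences of bounded quantifier rank over the signature. This gives both finiteness assertions. As in [2, Proposition 3], keep only the extremal disjuncts. We obtain finitely many obstructions, which we may take to be cores, with no homomorphism between distinct ones.

Suppose that an obstruction $P$ is not hierarchical. Then there are elements $u,v$ and literals $f,g,h$ such that $f$ has $u$ but not $v$, $g$ has $v$ but not $u$, and $h$ has both. Cut $P$ with $U=\{u\}$, $V=\{v\}$ and $W=\emptyset$. The dissociation $P'$ is inconsistent and has a projection $\pi:P'\to P$.

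Some obstruction maps to $P'$, and by extremality it is $P$. Since $P$ is a core, there is $\eta:P\to P'$ with $\pi\eta$ the identity. The literal $f$ forces $\eta(u)$ into the first half of $P'$, and $g$ forces $\eta(v)$ into the second. No literal has both these elements, so $h$ has no image. This is a contradiction. □

Now fix a cut of $P$. A *labelled graph* $G$ is a simple bipartite graph with a subset of $L$ on each left vertex, a subset of $R$ on each right vertex, and a subset of $M$ on each edge. An edge is *full* if its label is $M$. Let $P[G]$ consist of $K$ and the corresponding copies of all labels.

Homomorphisms of labelled graphs preserve sides and edges, and may enlarge labels. They induce homomorphisms of these partial structures.

**Lemma 10.** *Let the cut have minimum weight among all tight cuts. Let $Z$ be a labelled graph with only full edges and no isolated vertices, such that $P[Z]$ is consistent. If $G$ maps to $Z$ after its non-full edges are deleted, then $P[G]$ is consistent.*

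*Proof.* Use induction on the number of non-full edges; if there are none, then $P[G]\to P[Z]$. Replace a non-full edge $xy$ by full edges $xy'$ and $x'y$, where $x',y'$ are new vertices with empty labels. The resulting graph $G'$ satisfies the hypothesis, so $P[G']$ is consistent.

Cut $P[G]$ using the parts $U\times\{x\}$, $V\times\{y\}$ and $W\times\{(x,y)\}$, with all other elements central. The middle literals are those of the edge $xy$. The weight is less than $|M|$, so this cut is not tight. Its dissociation maps to $P[G']$, by sending the two copies of the edge to $xy'$ and $x'y$. Hence $P[G]$ is consistent. □

**Lemma 11.** *If some partial structure has a tight cut, then $\Phi$ is hard.*

*Proof.* Take a tight cut of minimum weight. We have $M\ne\emptyset$, since otherwise $P$ maps to its dissociation. Fix $h\in M$.

Order $L$ and $R$, and let $L_i,R_j$ denote initial segments. Consider disjoint full edges, one with end labels $(L_i,R_j)$ for each $(i,j)$. Those with $i=0$ or $j=0$ are jointly consistent, since they map to the dissociation. Add the remaining edges in lexicographic order, and let $(i,j)$ be the first to cause inconsistency.

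Absorb all preceding edges into $K$, enlarging $C$, and truncate $L,R$ to $L_i,R_j$. The new cut is tight and has the same weight. Let $f$ and $g$ be the last literals of $L$ and $R$. Call a vertex *marked* if its label is $L$ or $R$, and *unmarked* if it is $L-f$ or $R-g$.

Let $x_1,y_1$ be marked and $x_0,y_0$ unmarked. A full edge $x_1y_1$ is inconsistent. The two full edges $x_1y_0$ and $x_0y_1$ are jointly consistent, because they map into $K$. We are in *case A* if they remain consistent after a full edge $x_0y_0$ is added, and in *case B* otherwise.

Let $G$ be the complete bipartite graph on these four vertices. Make $x_1y_0$ and $x_0y_1$ full, and in case A also $x_0y_0$. Label the remaining edges by $M-h$. By Lemma 10, $P[G]$ is consistent. Extend it to a consistent structure on $D(\{x_0,x_1\},\{y_0,y_1\})$, and map this to an anchor $\mathbf N$. There, $f$ fails at $x_0$ and $g$ fails at $y_0$, since otherwise a full edge would have two marked ends.

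For the gadget, take a path $x^*,y,x,y^*$ with marked ends, unmarked inner vertices, and all edges labelled $M-h$. Let $\Pi$ be its partial structure together with a disjoint copy of $\mathbf N$. The new template is partitioned as follows.

- The elements belonging to $x$ and to the edge $xy^*$ form its part $U$.
- Those belonging to $y$ and to $x^*y$ form its part $V$.
- Those belonging to $xy$ form its part $W$.
- All others are central.

The designated literals are $f$ at $x$ and $g$ at $y$. Let $h_1,h_2,h_0$ be the copies of $h$ on $xy^*$, $x^*y$ and $xy$. Put $\lambda(h_1)=\lambda(h_2)=2$ and $\lambda(h_0)=1$, with $\lambda$ zero elsewhere. Let $\Gamma$ consist of the atom of $h_0$.

Suppose that $f,g$ have values $s,t$ in a consistent structure that includes $\Pi$. Then
$$h_1\le1-s,\qquad h_2\le1-t,\qquad h_0\le1-st.$$
In case B, moreover, $h_0,h_1,h_2$ cannot all hold. Subject to these constraints, the unique best assignment has $h_1=1-s$ and $h_2=1-t$, with $h_0=1-st$ in case A and $h_0=s\oplus t$ in case B.

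For any $a,b$, these values are attained at all pairs simultaneously. Indeed, pull back $\mathbf N$ along $x\mapsto x_{a_x}$, $y\mapsto y_{b_y}$, $x^*\mapsto x_1$ and $y^*\mapsto y_1$. So on $\mathrm{Opt}(a,b)$, each $h_0^{xy}$ is a fixed function of $(a_x,b_y)$. This function depends on both arguments, so the resulting family does not split. Lemma 8 applies. □

Lemmas 9 and 11 prove Theorem 6.

## 6 Factorization

It remains to prove Theorem 7. Throughout this section, $\Phi$ is neither hard nor zero. Fix obstructions from Theorem 6, each having at most $q$ literals, where $q\ge1$.

For a finite set $A$, an *$A$-pattern* is a set of at most $q$ literals, each containing $A$, that satisfies the hierarchical condition on its elements outside $A$. These elements are its *variables*. Up to renaming variables, there are finitely many $A$-patterns. A pattern *occurs at $A$* in $B$ if it has a homomorphism to $B$ that fixes $A$.

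A *fresh copy* of a pattern has new elements in place of its variables. For a set $\omega$ of patterns, let $[\omega]$ be the union of fresh copies of its members. For a partial structure $B$, let $B\langle A\rangle$ be the union of fresh copies of all $A'$-patterns, with $A'\subseteq A$, that occur at $A'$ in $B$.

**Lemma 12.** *Let $B$ and $Q$ be partial structures sharing only elements of $A$. If $B\langle A\rangle\cup Q$ is consistent, then so is $B\cup Q$.*

*Proof.* We show that an $A'$-pattern, with $A'\subseteq A$, that occurs in $B\cup Q$ also occurs in $B\langle A\rangle\cup Q$. Applied to the obstructions, which are $\emptyset$-patterns, this proves the lemma.

We use induction on the number of variables, and may assume that the pattern is connected through its variables. The claim is clear for a single literal without variables. Otherwise, some variable $v$ appears in every literal.

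If $v$ is mapped to an element $a\in A$, substitute $a$ for $v$ and apply induction to the resulting $(A'\cup\{a\})$-pattern. If $v$ is mapped outside $A$, the entire image lies in $B$ or lies in $Q$. In either case the claim follows. □

A *complex* is a non-empty finite family of finite sets that is closed under subsets. A *state* on a complex $\mathcal D$ is a maximal set $\omega$ of $A$-patterns, for $A\in\mathcal D$, such that $[\omega]$ is consistent.

**Lemma 13.** *States have the following properties.*

(a) *If $\omega$ is a state on $\mathcal D$ and $B\supseteq[\omega]$ is consistent, then every pattern occurring in $B$ at a set of $\mathcal D$ belongs to $\omega$.*

(b) *The restriction of a state to a subcomplex is a state.*

(c) *If $\omega$ is a state and $[\omega]\cup P$ is consistent, then $\omega$ extends to a state $\omega'$ on any larger complex such that $[\omega']\cup P$ is consistent.*

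(d) *If states on several complexes agree on their intersections, their union is a state.*

*Proof.* Part (a) follows from maximality.

For (b), let an $A$-pattern, with $A$ in the subcomplex, be consistent with the restriction. By (a), the restriction includes all patterns of $[\omega]\langle A\rangle$. By Lemma 12, the pattern is consistent with $[\omega]$, and so belongs to $\omega$.

For (c), choose $\omega'\supseteq\omega$ maximal subject to consistency with $P$. It includes every pattern that occurs in $[\omega']\cup P$ at a set of the larger complex. By Lemma 12, any such pattern consistent with $[\omega']$ is consistent with $[\omega']\cup P$. So $\omega'$ is a state.

For (d), maximality is inherited. To see consistency, add the patterns for the sets $A$ in order of increasing size. Before $A$ is treated, no literal contains $A$. By (a) and (b), all patterns occurring at proper subsets of $A$ belong to their states. Lemma 12 therefore permits the addition. □

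For a state $\omega$ on a complex of subsets of $D$, let $\mathcal M(\omega)$ be the set of structures $\mathbf B$ on $D$ with $\mathbf B\cup[\omega]$ consistent. An atom whose set of elements lies in the complex has its value determined by $\omega$. By (c), $\mathcal M(\omega)$ is the union of the sets $\mathcal M(\omega')$ over all extensions $\omega'$ to any given larger complex.

Write $\partial_SD$ for the complex of subsets of $D$ that do not include $S$. The next lemma is the heart of the proof.

**Lemma 14.** *Let $\emptyset\ne S\subseteq D_0\subseteq D$, and let $\omega$ be a state on $\partial_SD_0$. Let $s$ range over its extensions to all subsets of $D_0$, and $t$ over its extensions to $\partial_SD$. Then the family $\mathcal M(s\cup t)$ splits. The part belonging to $s$ can be chosen to consist of atoms containing $S$, and to include all such atoms over $D_0$.*

*Proof.* Each $s\cup t$ is a state by Lemma 13(d). The last assertion follows from splitting: an atom that is determined by one index and lies in the part of the other is constant, and can be moved.

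We use downward induction on $|S|$. If $|S|>r$, every atom is determined by $t$, and there is nothing to prove.

Assume first that $D=D_0\cup\{w\}$ with $w\notin D_0$. Put $T=S\cup\{w\}$, and let $\Gamma$ be the set of atoms over $D$ containing $T$. Every other atom is determined by $s$ alone or by $t$ alone. So it suffices to show that the projections $\mathcal C(s,t)$ of $\mathcal M(s\cup t)$ to $\Gamma$ split. Suppose that they do not. We construct a gadget satisfying Lemma 8.

*Selecting states.* For each $A$ with $S\subseteq A\subseteq D_0$ and each $A$-pattern, list consecutively the literals of a fresh copy. Then do the same again with new copies. We call the result the *left list*.

A *run* prescribes truth values for an initial segment of the first half of the list, consistently with $[\omega]$. It then makes each further entry true if this preserves consistency, and false otherwise. Its *outcome* $\alpha$ is the resulting partial structure. Let $s(\alpha)$ consist of all patterns that occur in $[\omega]\cup\alpha$ at subsets of $D_0$.

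This is a state. Indeed, let an $A$-pattern be consistent with $[s(\alpha)]$. By Lemma 12, it is consistent with $[\omega]\cup\alpha$. If $A\not\supseteq S$, it already belongs to $\omega$. Otherwise, the run has made its second copy true. Moreover, every state $s$ arises in this way, by prescribing that the first copies of its patterns be true.

Call two outcomes *adjacent* if they come from prescribed segments that differ only in their last entry. Shortening a segment one entry at a time shows that adjacency connects all outcomes.

Define the *right list*, its outcomes $\beta$, and the states $t(\beta)$ in the same manner, using the sets of $\partial_SD$ that contain $w$. By Lemma 2, there are adjacent $\alpha_0,\alpha_1$ and adjacent $\beta_0,\beta_1$ for which the four sets $\mathcal C(s_i,t_j)$ do not split, where $s_i=s(\alpha_i)$ and $t_j=t(\beta_j)$. Let $f$ and $g$ be the differing prescribed entries. Index the outcomes so that $f$ has value $i$ in $\alpha_i$ and $g$ has value $j$ in $\beta_j$.

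*The gadget.* The literal $g$ comes from a pattern for a set that omits some $u\in S$. Take an anchor $\mathbf N$, on new elements, to which all $\emptyset$-patterns of $\omega$ map.

Put $u$ in $U$ and $w$ in $V$. Put the other elements of $D$, and those of $\mathbf N$, in $C$. Consider a fresh element, in $[\omega]$ or in a list, that belongs to a copy of an $A$-pattern. Put it in $U$, $V$, $W$ or $C$ according as $A\cap\{u,w\}$ is $\{u\}$, $\{w\}$, $\{u,w\}$ or $\emptyset$. Then $f$ is left, $g$ is right, and $\Gamma$ consists of middle atoms.

Let $\Pi$ consist of $[\omega]$, $\mathbf N$, and the common prescribed values preceding $f$ and $g$. Let an entry that is $k$th from the end of its list contribute $2^k$ to $\lambda$.

*The optimal structures.* Given $a,b$, let $\Sigma$ be the union of $\mathbf N$ and all sets $([\omega]\cup\alpha_{a_x}\cup\beta_{b_y})^{xy}$. We claim that, for each pair $(x,y)$ and each assignment $\delta$ to $\Gamma$,
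$$\Sigma\cup\delta^{xy}\text{ is consistent}\iff\delta\in\mathcal C(s_{a_x},t_{b_y}).\tag{2}$$

The forward direction is immediate. For the converse, place the state $s_{a_{x'}}\cup t_{b_{y'}}$, which is defined on $\partial_TD$, on each copy $D^{x'y'}$. On $D^{xy}$, extend it to all subsets, consistently with $\delta^{xy}$. These states agree on their overlaps. By Lemma 13(d), they yield a consistent partial structure that includes $\delta^{xy}$ and the copies of $[\omega]$.

The rest of $\Sigma$ consists of $\mathbf N$ and of pieces, each of which is a copy of the part of an outcome belonging to one set $A$. Such a piece meets everything else only in the copy of $A$. Every pattern occurring in it at a subset of that copy belongs to the state. The same holds for $\mathbf N$, with $A=\emptyset$. Lemma 12 lets us add these pieces one at a time, which proves (2).

In particular, $\Sigma$ is consistent. The function $\lambda$ orders the assignments to each list lexicographically. So, given $\Pi$ and the values of $f$ and $g$, the two outcomes are the unique best assignments to the lists. They are attained at all pairs simultaneously, and hence $\mathrm{Opt}(a,b)$ is exactly the set of consistent structures that include $\Sigma$. By (2), the supports are as Lemma 8 requires.

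*Independence.* Fix $(x,y)$, and let $\omega_1$ be the copy of $s_{a_x}\cup t_{b_y}$ on $D^{xy}$. Apply the induction hypothesis to
$$T^{xy}\subseteq D^{xy}\subseteq D(X,Y)$$
and the state $\omega_1$, and take the union over both indices. This shows that $\mathcal M(\omega_1)$, on the domain $D(X,Y)$, has a factor $E$ that includes $\Gamma^{xy}$ and consists of atoms containing $T^{xy}$.

The set $\mathrm{Opt}(a,b)$ consists of the members of $\mathcal M(\omega_1)$ that include $\Sigma$. No literal of $\Sigma$ contains $T^{xy}$, so $E$ is also a factor of $\mathrm{Opt}(a,b)$. All other copies of $\Gamma$ lie outside $E$. This holds for every pair, so the restrictions are mutually independent.

Lemma 8 now shows that $\Phi$ is hard, a contradiction. This completes the case of one new element.

*Several new elements.* Let $D\setminus D_0=\{w_1,\dots,w_k\}$. Suppose that $t,t'$ agree on all sets avoiding some $w_i$. Let $\tilde s$ range over the states on all subsets of $D\setminus\{w_i\}$ that extend their common restriction. By the case just proved, the family with rows $\tilde s$ and columns $t,t'$ splits. Each row $s$ of the original family is a union of such rows, and the index set of this union is the same for both columns. So these two columns of the original family split as well.

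Any $t,t'$ are connected by steps of this kind. To see this, place $t'$ on a second copy of $D$, with new elements $w'_1,\dots,w'_k$ and the same $D_0$. Glue it to $t$ by Lemma 13(d), and extend the result to all subsets of the enlarged domain that do not include $S$. Restrict successively to
$$D_0\cup\{w'_1,\dots,w'_i,w_{i+1},\dots,w_k\},\qquad 0\le i\le k,$$
and rename. Lemma 2 now shows that the whole family splits. □

*Proof.* (Proof of Theorem 7) Fix a domain $D$. We prove the following for $m=r+1,r,\dots,1$.

> If $\omega$ is a state on the subsets of $D$ of size less than $m$, then the atoms of each non-singleton block of $\mathcal M(\omega)$ have at least $m$ elements in common.

For $m=r+1$, the set $\mathcal M(\omega)$ has just one member. Let $m\le r$. By Lemma 13, an extension $\omega'$ of $\omega$ to the sets of size $m$ amounts to an independent choice of an extension $s_S$ for each $m$-element set $S$.

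Apply Lemma 14 with $D_0=S$, and take unions over the states $t$ that extend the other choices. We obtain a set $E_S$ of atoms containing $S$ such that every $\mathcal M(\omega')$ is the product of two sets. One is a set of assignments to $E_S$ and depends only on $s_S$. The other depends only on the remaining choices. Hence $E_S$ is a factor of every $\mathcal M(\omega')$, and also of their union $\mathcal M(\omega)$.

Let $E^*$ be the set of atoms in no $E_S$. It too is a factor of all these sets. The projection of $\mathcal M(\omega')$ to $E^*$ is unaffected by changing any single choice. It is therefore the same for all $\omega'$, and equals the projection of $\mathcal M(\omega)$.

A block of $\mathcal M(\omega)$ lies in some $E_S$ or in $E^*$. In the first case, its atoms contain $S$. In the second, it is a block of $\mathcal M(\omega')$, and the statement for $m+1$ applies. This completes the induction.

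Finally, choose a state $\omega$ on $\{\emptyset\}$ and an anchor $\mathbf N$ with $[\omega]\to\mathbf N$. Let $\kappa$ be the universal sentence saying that every $\emptyset$-pattern that occurs belongs to $\omega$. By maximality of $\omega$, the anchor satisfies $\kappa$. By Lemmas 12 and 13(a), the following are equivalent for a structure $\mathbf B$:

- $\mathbf B\models\kappa$;
- $\mathbf B\sqcup[\omega]$ is consistent;
- $\mathbf B\sqcup\mathbf N$ is consistent.

So the models of $\kappa$ on $D$ form the set $\mathcal M(\omega)$. The case $m=1$ gives the required property of non-singleton blocks. A singleton block either has an element or is a nullary atom, whose value is fixed by $\omega$. □

## 7 Discussion

Our proof identifies two sources of hardness. One is a tight cut, as in Example 1. The other is a failure of the factorization in Lemma 14. The latter is needed, for instance, for the sentence
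$$\forall x\forall y\,\bigl(R(x)\to\neg(S_1(x,y)\wedge S_2(x,y))\bigr)\wedge\bigl(T(y)\to S_1(x,y)\vee S_2(x,y)\bigr),$$
whose obstructions are hierarchical. If neither source appears in any query produced by lowering the arity and subtracting components, then the proof of Theorem 4 yields a polynomial-time algorithm.

This criterion is semantic. We have not shown that it can be decided from the sentence, as the criterion of Dalvi and Suciu can in the positive case. It would be interesting to find a syntactic form of it.

The absence of equality is used whenever we take a pullback. With equality, an element of a model cannot always be duplicated, and problems such as counting matchings become directly expressible. We nevertheless expect the following to hold.

**Conjecture 15.** *For every universal relational sentence with equality, probabilistic query evaluation is polynomial-time solvable or #P-hard.*
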